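\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\theoremstyle{plain}
\newtheorem{mainthm}{\textsc{Theorem}}
\newtheorem{maincor}{\textsc{Corollary}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathscr X}
\newcommand{\Xev}{\mathscr X^{\mathrm{ev}}}
\newcommand{\A}{\mathscr A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spfl}{sf}

\title{Index theory and nonlinear stability for solitary waves\\ of generic fifth-order KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solitary wave of a Hamiltonian fifth-order KdV equation is a homoclinic orbit of a finite-dimensional Hamiltonian system, and so it has a Maslov index. This index is known to control the spectrum of the linearisation. We prove that, for a Baire generic energy density $F(u,u_x)$, it also decides the nonlinear dynamics. Every solitary wave faster than the linear waves is either orbitally unstable or asymptotically stable, and it is stable exactly when it locally minimises the energy at fixed mass. For all but countably many waves, this is read off from the Maslov index and the slope of the mass. No spectral hypothesis and no Fermi golden rule is assumed.

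The proof rests on a rigidity theorem valid at every amplitude: for generic $F$, a solution that decays exponentially to the right at one time, and to the left at a later time, is a travelling wave. In particular there are no exponentially localised breathers and no elastic collisions of fast solitary waves.
\end{abstract}

\tableofcontents

\section*{Introduction}

One of the main reasons for attaching an index to a homoclinic orbit is the stability problem for solitary waves. The fifth-order Korteweg--de Vries equation is the model case, and it is the first example mentioned by Hu and Portaluri in their index theory for unbounded orbits \cite{HP17}. Its steady part is a Hamiltonian system with two degrees of freedom \cite{KO92}, which may have infinitely many homoclinic orbits \cite{BCT96}. Chardard, Dias and Bridges computed the Maslov indices of many of them \cite{CDB09a,CDB09b}. The spectral flow formulas of \cite{CH07,HP17} turn such an index into a count of eigenvalues. What one really wants to know is whether it decides if the wave is stable.

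The classical answer covers the lowest indices. Nondegenerate constrained minimisers of the energy are stable. If the Hessian has exactly one negative direction, the slope of the mass separates stability from instability \cite{BSS87,GSS87}; see \cite{Lev99,KM18} for fifth-order equations. For higher indices there are parity criteria for instability \cite{GSS90,BD02}. These say nothing when the constrained index is even, since the negative directions may then belong to purely imaginary eigenvalues of negative Krein signature. Two-pulse waves of this type were reported to be spectrally stable in \cite{CP07}; see also \cite{PS22}. Embedded eigenvalues of negative signature can be pushed off the imaginary axis by perturbing the linearised operator \cite{CPV05,LZ22}. For Schr\"odinger equations, Cuccagna proved the instability of excited states under spectral assumptions and a nonlinear Fermi golden rule \cite{Cuc09}. As far as we know, a stability criterion covering waves of every index was not available for this class of equations. We prove one here for generic nonlinearities.

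The proof has two ingredients. The first is the scheme of Martel and Merle \cite{MM00,MM01}. Radiation falls behind a fast wave, so a solution that stays near the wave has exponentially localised limits, and a Liouville theorem must identify them. Their Liouville theorems concern ground states and use coercivity properties that are not available for a wave of high index.

The second ingredient is a Liouville theorem that does not refer to any solitary wave. If a solution is not a travelling wave, then $(t,x)\mapsto(u,u_x)$ is a local diffeomorphism somewhere. A bump of width $\Lambda^{-1}$ in $F(u,u_x)$ then acts as a source concentrated near finitely many points of space-time. It radiates at time frequency $\Lambda$, and the rest of the nonlinearity is too smooth to cancel the radiation. The destruction of bound states by resonance with the continuum is an old theme \cite{Sig93,SW99}; see \cite{GGSZ} for small Klein--Gordon breathers and \cite{Mun10} for inelastic collisions of gKdV solitons. Those results are perturbative. Here the solution is not required to be small, periodic, or close to a known one.

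Section \ref{sec:main} contains the definitions and the statements. Section \ref{sec:prel} collects what we need on the index, on the set of solitary waves and on the flux of mass. The rigidity theorem, which is the central step, is proved in Section \ref{sec:rig}, and the stability criterion in Section \ref{sec:stab}.

\section{Description of the problem and main results}\label{sec:main}

\subsection{Index and stability of solitary waves}

Fix $a\in\R$. Let $\X$ be the Fr\'echet space of functions $F=F(u,p)\in C^\infty(\R^2)$ whose derivatives of order at most two vanish at the origin, with the topology of locally uniform convergence of all derivatives. Let $\Xev$ be the subspace of functions even in $p$. On $H^2=H^2(\R)$ we consider the energy and the mass
\[
E(u)=\int\Big(\tfrac12u_{xx}^2+\tfrac a2u_x^2-F(u,u_x)\Big)dx,\qquad M(u)=\tfrac12\int u^2\,dx,
\]
and the Hamiltonian equation $u_t=\partial_xE'(u)$, that is,
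\begin{equation}\label{eq:kdv}
u_t=\partial_x^5u-a\,\partial_x^3u-\partial_x\big[F_u(u,u_x)\big]+\partial_x^2\big[F_p(u,u_x)\big].
\end{equation}
The Kawahara equation corresponds to $F=u^3/3$. Higher-order water wave models also contain a term $up^2$.

A \emph{solution} on an interval $I$ is a weakly continuous map $u:I\to H^2$ that satisfies \eqref{eq:kdv} in distributions. A solution on $[0,T)$ is an \emph{energy solution} if $E(u(t))\le E(u(0))$ for all $t$. Energy solutions exist for all data in $H^2$ (Lemma \ref{lem:exist}). We never use uniqueness.

A \emph{solitary wave of speed $c$} is a nonzero $\phi\in H^2$ with $E'(\phi)+c\phi=0$. Then $\phi$ belongs to every $H^k$ and $\phi(x-ct)$ solves \eqref{eq:kdv}. The group velocity of linear waves is $-5\xi^4-3a\xi^2$, and its maximum is
\[
c_*:=\tfrac9{20}\,a_-^2,\qquad a_-:=\max(-a,0).
\]
We consider speeds $c>c_*$. For $a\ge0$ this just means $c>0$.

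Put $Q=(\phi,\phi')$ and $P=(-\phi'''+a\phi'-F_p(Q),\,\phi'')$. Then $w=(P,Q)$ solves $w'=J\nabla H(w)$, where
\begin{equation}\label{eq:H}
H=P_1Q_2+\tfrac12P_2^2-\tfrac a2Q_2^2-\tfrac c2Q_1^2+F(Q),\qquad J=\begin{pmatrix}0&-I\\ I&0\end{pmatrix}.
\end{equation}
The origin is hyperbolic because $\xi^4+a\xi^2+c>0$ on $\R$, and $w$ is homoclinic to it. Let $E^s(\tau)$ and $E^u(\tau)$ be the stable and unstable Lagrangian planes along $w$. The \emph{geometrical index} of \cite{HP17} is
\[
\iota(\phi):=-\mu^{\mathrm{CLM}}\big(E^s(\tau),E^u(-\tau);\ \tau\in[0,+\infty)\big),
\]
where $\mu^{\mathrm{CLM}}$ is the Maslov index of a pair of Lagrangian paths \cite{CLM94}.

Let $L=E''(\phi)+c$. If $\ker L=\R\phi'$, the wave continues to a smooth branch parametrised by the speed. We write $M'(c)$ for the derivative of the mass along this branch.

\begin{defn}
Let $\phi$ be a solitary wave of speed $c>c_*$, and let $d(u)=\inf_y\|u-\phi(\cdot-y)\|_{H^2}$. We call $\phi$
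\begin{itemize}
\item \emph{nondegenerate} if $\ker L=\R\phi'$ and $M'(c)\ne0$;
\item a \emph{local minimiser} if $E(u)\ge E(\phi)$ for all $u$ near $\phi$ in $H^2$ with $M(u)=M(\phi)$;
\item \emph{stable} if for every $\eps>0$ there is $\delta>0$ such that every energy solution with $d(u(0))<\delta$ satisfies $d(u(t))<\eps$ as long as it is defined, and \emph{unstable} otherwise;
\item \emph{asymptotically stable} if it is stable and the following holds for each $\beta\in(c_*,c)$. For every energy solution on $[0,\infty)$ with $d(u(0))$ small enough, there are a solitary wave $\phi_+$ of speed $c_+$ and a $C^1$ function $y$ such that, as $t\to+\infty$,
\begin{equation}\label{eq:conv}
y'(t)\to c_+,\qquad \|u(t)-\phi_+(\cdot-y(t))\|_{H^s(x>\beta t)}\to0\quad\text{for all }0\le s<2.
\end{equation}
\end{itemize}
\end{defn}

\begin{mainthm}[\textbf{Stability criterion}]\label{thm:1}
There is a residual set $\mathscr R\subset\X$ such that, for every $F\in\mathscr R$ and every solitary wave $\phi$ of speed $c>c_*$, the following are equivalent:
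\begin{itemize}
\item[(i)] $\phi$ is stable;
\item[(ii)] $\phi$ is asymptotically stable;
\item[(iii)] $\phi$ is a local minimiser.
\end{itemize}
Up to translations these waves form smooth curves, and all but countably many of them are nondegenerate. For a nondegenerate wave, (i)--(iii) are equivalent to
\begin{itemize}
\item[(iv)] either $\iota(\phi)=1$ and $M'(c)>0$, or $\iota(\phi)=0$ and $M'(c)<0$.
\end{itemize}
For $F$ in a residual subset of $\Xev$, conditions (i)--(iv) are equivalent for every nondegenerate wave of speed $c>c_*$.
\end{mainthm}

\begin{maincor}[\textbf{Instability without a parity condition}]\label{cor:1}
If $F\in\mathscr R$, every solitary wave with $c>c_*$ and $\iota(\phi)\ge2$ is unstable.
\end{maincor}

\begin{rem}
A nondegenerate wave of any one equation persists, with the same index and the same sign of $M'(c)$, for an open set of $F$. Theorem \ref{thm:1} decides its stability for generic $F$ in that set. It makes no claim about a prescribed $F$ such as $u^3/3$. If $a\ge0$, it covers all the speeds at which the origin of \eqref{eq:H} is hyperbolic. If $a<0$, it leaves out the range $a^2/4<c\le9a^2/20$, where linear waves can keep up with the solitary wave.
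\end{rem}

\subsection{Rigidity of localised motions}

The next result has no restriction on speed or amplitude.

\begin{mainthm}[\textbf{Rigidity}]\label{thm:2}
For $F$ in a residual subset of $\X$, and also for $F$ in a residual subset of $\Xev$, the following holds. Let $u$ be a solution on $[t_1,t_2]$, $t_1<t_2$, such that for some $\alpha>0$
\begin{equation}\label{eq:two}
\int_0^\infty e^{\alpha x}u(t_1,x)^2\,dx+\int_{-\infty}^0e^{-\alpha x}u(t_2,x)^2\,dx<\infty .
\end{equation}
Then either $u=0$, or $u(t,x)=\phi(x-ct)$ for a solitary wave $\phi$ of some speed $c\in\R$.
\end{mainthm}

\begin{maincor}[\textbf{Liouville theorem}]\label{cor:2}
Let $F$ be as in Theorem \ref{thm:2}, and let $u\neq0$ be a solution on $\R$, bounded in $H^2$. Assume that for some $b>c_*$
\[
\lim_{t\to-\infty}\int_{x>bt}u^2\,dx=\lim_{t\to+\infty}\int_{x<bt}u^2\,dx=0 .
\]
Then $u$ is a single travelling solitary wave. In particular, no collision of solitary waves with distinct speeds larger than $c_*$ is elastic.
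\end{maincor}

\begin{rem}
Genericity cannot be dropped from Theorem \ref{thm:2}. For $a=0$ and $F=5up^2-\frac52u^4$, Equation \eqref{eq:kdv} is Lax's integrable equation, and its multi-solitons satisfy \eqref{eq:two}. Uniqueness theorems based on decay at two times are known for KdV-type equations \cite{EKPV07}. They require superexponential decay and lead to $u=0$.
\end{rem}

\section{Maslov index, solitary waves and mass flux}\label{sec:prel}

Throughout, $\langle\cdot,\cdot\rangle$ denotes the $L^2$ pairing.

\subsection{The geometrical index as a Morse index}

Let $\phi$ have speed $c>c_*$. The operator $L$ is a relatively compact perturbation of the positive definite operator $L_*=\partial^4-a\partial^2+c$. Hence it has a finite number $m^-(L)$ of negative eigenvalues.

Put $B=D^2H(w)$ and $B_*=D^2H(0)$. We use the index theorem of Chen and Hu \cite{CH07} in the form of \cite[Corollary 1]{HP17}:
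\begin{equation}\label{eq:sf}
\iota(\phi)=-\spfl\big(-J\partial_x-B_*-s(B-B_*);\ s\in[0,1]\big).
\end{equation}
In this spectral flow a zero eigenvalue at an endpoint is counted with the positive ones. The next lemma is essentially known; compare \cite{CDB09a,GSS90}.

\begin{lem}\label{lem:index}
We have $\iota(\phi)=m^-(L)$. A wave with $\iota(\phi)\ge2$ is not a local minimiser. A nondegenerate wave is a local minimiser if and only if it satisfies (iv).
\end{lem}

\begin{proof}
Let $A_{s,\lambda}$ be the operator in \eqref{eq:sf}, with $c$ replaced by $c+\lambda$ in the quadratic part of $H$ and with $w$ unchanged. Taking the $Q_1$-component identifies $\ker A_{s,\lambda}$ with $\ker(L_*+s(L-L_*)+\lambda)$. So $A_{s,\lambda}$ is invertible for $s=0$, $\lambda\ge0$, and for $\lambda=\lambda_0$ large and all $s\in[0,1]$. Homotopy invariance gives
\[
\iota(\phi)=\spfl(A_{1,\lambda};\ \lambda\in[0,\lambda_0]).
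\]
The crossing form of this path is $\int Q_1^2$, which is positive definite on the kernel. Thus $\iota(\phi)=\sum_{\lambda>0}\dim\ker(L+\lambda)=m^-(L)$.

The Hessian of $E$ on $\{M=M(\phi)\}$ is the form of $L$ restricted to $\phi^\perp$. It has a negative direction if $m^-(L)\ge2$. Now let $\phi$ be nondegenerate. Then $k=\partial_c\phi$ satisfies $Lk=-\phi$ and $\langle Lk,k\rangle=-M'(c)\ne0$. So $H^2=\R k\oplus\phi^\perp$ is an $L$-orthogonal splitting. The restricted form has kernel $\R\phi'$. Its index is $m^-(L)-1$ if $M'(c)>0$, and $m^-(L)$ if $M'(c)<0$. If this index is positive, $\phi$ is not a local minimiser. If it is zero, the form is coercive transversally to $\phi'$, because $L$ is Fredholm, and $\phi$ is a local minimiser.
\end{proof}

\subsection{The set of solitary waves}

In this subsection all speeds exceed $c_*$. Given a wave $\phi$, let $Z=\{z\in H^2:\langle z,\phi'\rangle=0\}$. Every function close to $\phi$ has a translate in $\phi+Z$ that is close to $\phi$. Let $\Pi$ be the $L^2$-orthogonal projection with kernel $\R\phi'$, extended to $H^{-2}$, and set
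\[
\Phi_F(z,c')=\Pi\big(E'(\phi+z)+c'(\phi+z)\big)\in\Pi H^{-2},\qquad (z,c')\in Z\times\R .
\]
If $\Phi_F(z,c')=0$, then $u=\phi+z$ is smooth and $E'(u)+c'u=\lambda\phi'$. Pairing with $u'$ gives $\lambda=0$ when $z$ is small. So the zeros near $(0,c)$ are exactly the nearby waves in $\phi+Z$.

The map $\Phi_F$ is smooth. Its differential at $(0,c)$ is $(k,\gamma)\mapsto Lk+\gamma\phi$, which is Fredholm of index one. We call $\phi$ \emph{regular} if this differential is onto. Equivalently, the solutions of $Lk+\gamma\phi=0$ in $H^2\times\R$ form a two-dimensional space, so regularity can be tested with the map $\Phi_F$ based at any nearby wave. Near a regular wave the zeros form a smooth curve $s\mapsto(\phi_s,c_s)$ with $(\phi_0,c_0)=(\phi,c)$. Put
\[
\gamma(s)=\frac{dc_s}{ds},\qquad \mu(s)=\frac d{ds}M(\phi_s).
\]
A wave is nondegenerate exactly when it is regular and $\gamma(0)\mu(0)\ne0$.

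\begin{defn}
A wave is \emph{tame} if it is regular and $\mu(s)\ne0$ for all small $s\ne0$.
\end{defn}

Nondegenerate waves are tame. The following is a transversality statement of Sard--Smale type.

\begin{prop}\label{prop:tame}
For $F$ in a residual subset of $\X$, every wave is tame, and up to translations only countably many waves are degenerate.
\end{prop}

\begin{proof}
\emph{Step 1: perturbations.} Let $\phi$ be a wave for $F_0$. Over a small interval around an attained nonzero regular value of $\phi$, the plane curve $(\phi,\phi')$ consists of finitely many graphs $p=h_j(u)\neq 0$. Two of them cannot agree on a subinterval. Otherwise $\phi$ would agree on an interval with a nontrivial translate of itself, and it would be periodic by uniqueness for \eqref{eq:H}. So on a smaller interval $I$ the graphs stay a positive distance apart. Choose one of them, $p=h(u)$, traced for $x\in I'$. For $j=1,2$ put
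\[
G_j(u,p)=\chi(u)\,\zeta(p-h(u))\,(p-h(u))^j\in\X .
\]
Here $\chi\in C_c^\infty(I)$, and $\zeta$ equals $1$ near $0$ and has support so small that $G_j$ vanishes near the other graphs.

Let $0\ne k\in Z$ satisfy $Lk+\gamma\phi=0$. On $I'$ set $\nu=k'-h'(\phi)k=\phi'\,(k/\phi')'$. If $\nu\equiv0$, then $k=\lambda\phi'$ on $I'$. This forces $\gamma=0$ and then $k=\lambda\phi'$ on $\R$, which is impossible. So for a suitable $\chi$ both integrals
\begin{equation}\label{eq:G}
\int\nabla G_1(\phi,\phi')\cdot(k,k')=\int_{I'}\chi(\phi)\nu,\qquad
\int D^2G_2(\phi,\phi')[(k,k')]^2=2\int_{I'}\chi(\phi)\nu^2
\end{equation}
are nonzero.

\emph{Step 2: regularity.} The cokernel of $D\Phi_{F_0}(0,c)$ is represented by a subspace of $Z\cap\ker L$. By the first formula in \eqref{eq:G}, there is a finite-dimensional space $\mathscr G\subset\X$ such that $(G,z,c')\mapsto\Phi_{F_0+G}(z,c')$ is a submersion at $(0,0,c)$. The same then holds on a fixed neighbourhood of that point with $F_0$ replaced by any $F$ in a neighbourhood $\mathscr O$ of $F_0$. Let $\mathscr B$ be a small closed ball around $(0,c)$. By Sard's theorem, for $F\in\mathscr O$ and almost every small $G\in\mathscr G$, all zeros of $\Phi_{F+G}$ in $\mathscr B$ are regular.

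On $\mathscr B$ the maps $\Phi_F$ are $C^1$-close to a fixed affine Fredholm map. Hence, if $F_n\to F$ in $\mathscr O$, any sequence of zeros of $\Phi_{F_n}$ in $\mathscr B$ has a convergent subsequence. So the set of $F\in\mathscr O$ with a non-regular zero in $\mathscr B$ is closed in $\mathscr O$ and nowhere dense.

\emph{Step 3: the zeros of $\gamma\mu$.} Suppose that $\phi$ is regular. For $F$ near $F_0$, parametrise the curve of zeros by a fixed linear functional $s\in[-s_0,s_0]$ of $(z,c'-c)$. Let $(k,\gamma)$ be its tangent at $s=0$. Then $k\neq0$ and $\mu=\langle k,\phi\rangle$.

The gradient of $G_2$ vanishes on the curve $(\phi,\phi')$, so $(\phi,c)$ remains a wave for $F_0+\theta G_2$. Differentiate $Lk+\gamma\phi=0$ with respect to $\theta$ at $\theta=0$ and pair with $k$. By \eqref{eq:G},
\[
\gamma\,\partial_\theta\mu-\mu\,\partial_\theta\gamma=\langle(\partial_\theta L)k,k\rangle\ne0 .
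\]
Thus at $s=0$, $F=F_0$, either $\gamma\mu\ne0$ or $\partial_\theta(\gamma\mu)\ne0$. The same alternative holds for all $|s|\le s_0$ and all $F$ near $F_0$, if $s_0$ is small. By Sard's theorem, the set of these $F$ for which $\gamma\mu$ has a multiple zero in $[-s_0,s_0]$ has empty interior. It is also relatively closed.

The triples $(F_0,\phi,c)$ form a separable metric space. So countably many neighbourhoods from Step 2 cover all triples, and countably many from Step 3 cover the regular ones. Outside a meagre set of $F$, every wave is therefore regular and $\gamma\mu$ has only simple zeros. All waves are then tame, and the degenerate ones are isolated modulo translations, hence countable.
\end{proof}

\subsection{The flux of mass}

We write $v=(u,u_x)$. The following identity is the fifth-order version of Kato's \cite{Kat83}.

\begin{lem}\label{lem:kato}
Let $u$ be a solution and let $\psi$ be a smooth function, bounded together with all its derivatives. With $\psi$ evaluated at $x-bt-x_0$, the function $t\mapsto\int u^2\psi$ is locally Lipschitz and
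\begin{equation}\label{eq:kato}
\begin{split}
\frac d{dt}\int u^2\psi={}&-\int(5u_{xx}^2+3au_x^2+bu^2)\psi'+\int(5u_x^2+au^2)\psi'''-\int u^2\psi^{(5)}\\
&+2\int(uF_u+2u_xF_p-F)\psi'+2\int uF_p\,\psi'' .
\end{split}
\end{equation}
In particular $M$ is conserved, and $u$ is continuous with values in $H^s$ for every $s<2$.
\end{lem}

\begin{proof}
Mollify \eqref{eq:kdv} in $x$, multiply by $2\psi$ times the mollified solution, and integrate by parts. At most two derivatives of $u$ appear in the result, so the mollification can be removed. The nonlinear term becomes $2\int(u\psi)_xF_u+(u\psi)_{xx}F_p$. Since $u_xF_u+u_{xx}F_p=\partial_x[F(v)]$, this is the second line of \eqref{eq:kato}. The choice $\psi=1$ gives conservation of mass. Together with weak continuity this gives continuity in $L^2$, and interpolation does the rest.
\end{proof}

From now on $\psi(x)=(1+e^{-\alpha x})^{-1}$ with $0<\alpha\le1$. Then $\psi'=\alpha\psi(1-\psi)$ and $|\psi^{(j)}|\le C_j\alpha^{j-1}\psi'$ for $j\geq 1$. We also have
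\begin{equation}\label{eq:ibp}
\int u_x^2\psi'=-\int uu_{xx}\psi'+\tfrac12\int u^2\psi''' .
\end{equation}

\begin{lem}\label{lem:mono}
Let $b>c_*$. There are $\alpha,\delta_0>0$, depending only on $a,b,F$, such that every solution with $\|u(t)\|_{H^2}\le K$ satisfies
\[
\frac d{dt}\int u^2\psi(x-bt-x_0)\,dx\le C_K\sup\big\{e^{-\alpha|x-bt-x_0|}:\ |v(t,x)|>\delta_0\big\}.
\]
The supremum of the empty set is $0$.
\end{lem}

\begin{proof}
The form $5X^2+3a_-XY+bY^2$ is positive definite, because $9a_-^2<20b$. By \eqref{eq:ibp}, the first line of \eqref{eq:kato} is therefore at most $-\kappa\int(u_{xx}^2+|v|^2)\psi'$ for some $\kappa>0$, if $\alpha$ is small. Where $|v|\le1$, the integrand of the second line is at most $C|v|^3\psi'$. It is absorbed where $|v|\le\delta_0$, for $\delta_0$ small. Elsewhere it is at most $C_K|v|^2\psi'$.
\end{proof}

We shall use the following compactness property. A sequence of solutions bounded in $H^2$ on a compact interval has time derivatives bounded in $H^{-3}$. So a subsequence converges weakly in $H^2$ at each time, the corresponding $v$ converge locally uniformly, and the limit is a solution.

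\begin{lem}\label{lem:exist}
Let $u_0\in H^2$ and $K>\|u_0\|_{H^2}$. There is an energy solution with $u(0)=u_0$ that either is defined on $[0,\infty)$ or satisfies $\|u(t)\|_{H^2}>K$ at some time.
\end{lem}

\begin{proof}
First let $F$ have compact support. Let $\Pi_N$ be the projection onto the frequencies $|\xi|\le N$. The ordinary differential equation $u_t=\partial_x\Pi_NE'(u)$ on $\Pi_NL^2$, with datum $\Pi_Nu_0$, conserves $E$ and $M$. Since $|F(v)|\le C|v|^2$, its solutions are global and bounded in $H^2$ uniformly in $N$. As above, a subsequence converges to a solution of \eqref{eq:kdv}. The limit conserves mass, so at each time the convergence is strong in $L^2$, hence in $H^1\cap W^{1,\infty}$. Lower semicontinuity gives $E(u(t))\le E(u_0)$.

In general, cut $F$ off outside a ball of radius $\rho+1$, where $\rho$ bounds $\|v\|_\infty$ on $\{\|u\|_{H^2}\le K\}$. The function $t\mapsto\|v(t)\|_\infty$ is continuous. Restrict the solution just constructed to the maximal interval $[0,T)$ on which $\|v(t)\|_\infty<\rho+1$.
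\end{proof}

\section{A rigidity theorem for generic Hamiltonians}\label{sec:rig}

Let $R$ be a positive integer. We say that $U$ is an \emph{$R$-localised solution} if it solves \eqref{eq:kdv} in distributions on the strip $|t|<3/R$, and $V=(U,U_x)$ is continuous with
\[
|V(t,x)|\le Re^{-|x|/R}.
\]
We regard the equation as an ordinary differential equation in $x$ for functions of time. Accordingly we use the norms
\[
\|f\|_s=\int_\R\|f(\cdot,x)\|_{H^s(\R)}\,dx,\qquad |f|_s=\sup_x\|f(\cdot,x)\|_{H^s(\R)} .
\]
Put $q(\mu)=\mu^5-a\mu^3$. For a cutoff $\eta=\eta(t)\in C_c^\infty(-3/R,3/R)$ we have
\begin{equation}\label{eq:cut}
(\partial_t-q(\partial_x))(\eta U)=h_0+\partial_xh_1+\partial_x^2h_2,
\end{equation}
where $h_0=\eta'U$, $h_1=-\eta F_u(V)$ and $h_2=\eta F_p(V)$.

We recall Moser's estimate \cite{Tay00}. If $s\ge0$, $f$ is smooth and $f(0)=0$, then
\begin{equation}\label{eq:moser}
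\|f(Y)\|_{H^s}\le C\|Y\|_{H^s}\qquad\text{for }Y\in H^s\cap L^\infty(\R;\R^2).
\end{equation}
The constant depends on $s$, on $\|Y\|_\infty$, and on finitely many derivatives of $f$ on a bounded set. The number of derivatives depends only on $s$.

\subsection{Smoothing in time}

The first lemma is a variant of the inhomogeneous smoothing estimate of Kenig, Ponce and Vega \cite{KPV93}.

\begin{lem}\label{lem:gain}
Let $U$ be $R$-localised and let $s\ge0$. If $\|\eta\nabla F(V)\|_s+\|\eta'U\|_s\le K$, then
\[
|\eta V|_{s+1/5}+\|\eta V\|_{s+1/10}\le C,
\]
where $C$ depends only on $a,R,\eta,s,K$.
\end{lem}

\begin{proof}
Let a hat denote the Fourier transform in $t$. For $|\tau|\ge\tau_0$, with $\tau_0$ large, the five roots $\mu_j$ of $q(\mu)=i\tau$ are simple, with $|\mu_j|\asymp|\tau|^{1/5}$ and $|q'(\mu_j)|\asymp|\tau|^{4/5}$. Let $e_j=e^{\mu_jx}\mathbf 1_{x>0}$ if $\operatorname{Re}\mu_j\le0$, and $e_j=-e^{\mu_jx}\mathbf 1_{x<0}$ otherwise. The sum $\sum_j\mu_j^n/q'(\mu_j)$ equals $0$ for $0\le n\le3$ and $1$ for $n=4$. Hence $\Gamma=-\sum_je_j/q'(\mu_j)$ is a fundamental solution of $i\tau-q(\partial_x)$, and
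\[
\|\partial_x^n\Gamma\|_\infty\le C|\tau|^{-1/5}\qquad(0\le n\le3).
\]
Since $\widehat{\eta U}(\tau,\cdot)$ is integrable and $\Gamma$ is bounded, we may convolve \eqref{eq:cut} with $\Gamma$. This gives $\widehat{\eta U}=\sum_{n=0}^2(\partial_x^n\Gamma)*\hat h_n$. Differentiating once more,
\[
|\widehat{\eta V}(\tau,x)|\le C|\tau|^{-1/5}\sum_{n=0}^2\int|\hat h_n(\tau,x')|\,dx'\qquad(|\tau|\ge\tau_0).
\]
Minkowski's inequality now bounds $|\eta V|_{s+1/5}$, the frequencies $|\tau|\le\tau_0$ being controlled by $\|V\|_\infty$. Interpolate with $\|\eta V(\cdot,x)\|_{L^2}\le Ce^{-|x|/R}$. The $H^{s+1/10}$ norm then decays exponentially in $x$, and so it is integrable.
\end{proof}

\begin{lem}\label{lem:smooth}
An $R$-localised solution is smooth. Each of the norms $\|\eta V\|_s$ and $|\eta V|_s$, and the supremum of each derivative of $U$ on a smaller closed strip, is bounded in terms of finitely many derivatives of $F$ on a bounded set. The number of derivatives of $F$ depends only on $s$, or on the order of the derivative of $U$.
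\end{lem}

\begin{proof}
The norms $\|\eta V\|_0$ are bounded for all cutoffs. If $\eta_1=1$ near $\operatorname{supp}\eta$, then \eqref{eq:moser} gives $\|\eta\nabla F(V)\|_s+\|\eta'U\|_s\le C\|\eta_1V\|_s$. So Lemma \ref{lem:gain} can be iterated, with a gain of $1/10$ at each step. Thus $V$ is bounded in $L^\infty(\R;H^s(I))$ for every $s$ and every relatively compact time interval $I$.

Suppose that $V\in W^{j,\infty}(\R;H^s(I))$ for an integer $s\ge1$. Then $\nabla F(V)$ is in the same space, and \eqref{eq:kdv} gives $\partial_x^5U\in W^{j-2,\infty}(\R;H^{s-1}(I))$. Since $U$ is bounded, $V\in W^{j+2,\infty}(\R;H^{s-1}(I))$. Induction on $j$ completes the proof.
\end{proof}

\subsection{Radiation from a small bump}

Let $v_0=(u_0,p_0)$ with $p_0\ne0$, and put $v_0^*=(u_0,-p_0)$. Let $\A(R,v_0)$ be the set of those $F\in\X$ for which some $R$-localised solution satisfies:
\begin{itemize}
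\item[(a)] $V(0,x)=v_0$ for some $x$;
\item[(b)] $|\det DV|\ge1/R$ at all points of the strip $|t|<2/R$ where $\operatorname{dist}(V,\{v_0,v_0^*\})<1/R$.
\end{itemize}
Here $DV$ is the Jacobian matrix with respect to $(t,x)$.

\begin{prop}\label{prop:nowhere}
The set $\A(R,v_0)$ is closed and nowhere dense in $\X$. Its intersection with $\Xev$ is closed and nowhere dense in $\Xev$.
\end{prop}

\begin{proof}
Let $F_n\to F$ with $F_n\in\A(R,v_0)$. By Lemma \ref{lem:smooth}, a subsequence of the corresponding solutions converges in $C^\infty_{\rm loc}$. The points in (a) stay bounded because $v_0\ne0$. Both (a) and (b) pass to the limit, so the set is closed.

Suppose that $F_0$ is an interior point, in either space. Choose a radial function $g\in C_c^\infty(\R^2)$, supported in the unit disc, with $\int g=1$. For an integer $m$ and large $\Lambda$ put
\[
G(v)=\Lambda^{1/2-m}\big[g(\Lambda(v-v_0))+g(\Lambda(v-v_0^*))\big]\in\Xev .
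\]
Then $G\to0$ in $C^{m-1}$ as $\Lambda\to\infty$. Fix $m$ so large that $F=F_0+G\in\A(R,v_0)$ for all large $\Lambda$, and let $U$ be a corresponding solution. By Lemma \ref{lem:smooth} we may also take $m$ so large that $V$ is bounded in $C^2$ on $|t|\le2/R$, and that $\|\eta V\|_2+|\eta V|_2$ is bounded for each cutoff. In this proof ``bounded'' always means uniformly in $\Lambda$.

\emph{Step 1: the support of the source.} Let $z_j=(t_j,x_j)$ be the points with $|t_j|\le3/(2R)$ at which $V\in\{v_0,v_0^*\}$. They lie in a fixed compact set. Consider any point of this strip where $V$ is within $1/(2R)$ of $v_0$ or $v_0^*$. By (b) and the $C^2$ bound, $V$ is a uniformly bi-Lipschitz diffeomorphism on a disc of fixed radius around that point. So the $z_j$ are uniformly separated, and their number is bounded. Moreover, for $|t|\le1/R$, the function $\nabla G(V)$ vanishes outside the discs $|z-z_j|\le C_0/\Lambda$. We take $C_0\ge\|DV(z_j)^{-1}\|$ for all $j$.

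Pass to a sequence $\Lambda\to\infty$ along which the number of points is constant, the $z_j$ converge to distinct points $(t_j^\infty,x_j^\infty)$, and $DV(z_j)$ converges to an invertible matrix $A_j$. By (a) we may assume $t_1=0$ and $V(z_1)=v_0$.

\emph{Step 2: an upper bound.} We claim that for every $\eta\in C_c^\infty(-1/R,1/R)$
\begin{equation}\label{eq:upper}
\|\eta V\|_{m+1/10}+\|\eta\nabla F_0(V)\|_{m+1/10}+\|\eta\nabla G(V)\|_m\le C .
\end{equation}
Let $2\le s\le m$, and assume that $\|\eta V\|_s+|\eta V|_s$ is bounded for all such cutoffs. Fix $\eta$, and take another such cutoff $\eta_1$ equal to $1$ near $\operatorname{supp}\eta$. Consider an index $j$ whose disc meets $\operatorname{supp}\eta\times\R$. For $|x-x_j|\le C_0/\Lambda$ set
\[
Y(\sigma)=\Lambda\big(V(t_j+\sigma/\Lambda,x)-V(z_j)\big),\qquad|\sigma|<C_0+1 .
\]
Both $Y$ and $Y'$ are bounded. Furthermore $Y''(\sigma)=\Lambda^{-1}\partial_t^2(\eta_1V)(t_j+\sigma/\Lambda,x)$, so
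\[
\|Y''\|_{H^{s-2}}\le C\Lambda^{-1/2}|\eta_1V|_s .
\]
Hence $Y$ is bounded in $H^s(-C_0-1,C_0+1)$. By \eqref{eq:moser} so is $\nabla g(Y)$. This function vanishes for $|\sigma|>C_0$, so its extension by zero is bounded in $H^s(\R)$.

Returning to the variable $t$ multiplies the $H^s$ norm by at most $\Lambda^{s-1/2}$. The relevant values of $x$ form a set of measure $O(\Lambda^{-1})$. Therefore
\[
\|\eta\nabla G(V)\|_s\le C\Lambda^{3/2-m}\,\Lambda^{s-1/2}\,\Lambda^{-1}=C\Lambda^{s-m}\le C .
\]
The terms $\eta\nabla F_0(V)$ and $\eta'U$ are bounded in the same norm by \eqref{eq:moser}, since $F_0$ is fixed. Lemma \ref{lem:gain} now gives the assumption with $s+1/10$ in place of $s$. Starting from $s=2$, we reach \eqref{eq:upper} in finitely many steps.

\emph{Step 3: absence of radiation.} Choose $\eta$ with $\eta(0)=1$ and with support so small that it contains no $t_j^\infty\ne0$. Let $\tilde f(\tau,\xi)=\iint e^{-i(\tau t+\xi x)}f\,dt\,dx$. For large $\tau$, let $\xi(\tau)\sim\tau^{1/5}$ be the real root of $\xi^5+a\xi^3=\tau$.

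Since $\eta U$ is integrable, its Fourier transform is continuous. So the transform of the left side of \eqref{eq:cut} vanishes on the curve $\xi=\xi(\tau)$, and on this curve
\begin{equation}\label{eq:norad}
\tilde h_2=i\xi^{-1}\tilde h_1+\xi^{-2}\tilde h_0 .
\end{equation}
Define the seminorm
\[
[f]=\Lambda^m\Big(\int_\Lambda^{2\Lambda}|\tilde f(\tau,\xi(\tau))|^2\,d\tau\Big)^{1/2}.
\]
Minkowski's inequality gives $[f]\le C\Lambda^{m-s}\|f\|_s$. From \eqref{eq:upper} and \eqref{eq:norad} we obtain
\begin{equation}\label{eq:small}
[\eta\,\partial_pG(V)]\le[\eta\,\partial_pF_0(V)]+C\Lambda^{-1/5}\big([h_1]+[h_0]\big)\le C\Lambda^{-1/10}.
\end{equation}

\emph{Step 4: a lower bound.} We now compute the left side of \eqref{eq:small} directly. Put $\tau=\Lambda\sigma$, and substitute $z=z_j+\zeta/\Lambda$ in the $j$-th disc. There $\Lambda(V(z)-V(z_j))\to A_j\zeta$ uniformly, and $\xi(\tau)/\Lambda\to0$. So, uniformly for $\sigma\in[1,2]$, the transform of $\eta\,\partial_pG(V)$ at $(\tau,\xi(\tau))$ equals
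\[
\Lambda^{-m-1/2}\Big(\sum_{j:\ t_j^\infty=0}e^{-i\theta_j(\sigma)}b_j(\sigma)+o(1)\Big),
\]
where
\[
\theta_j(\sigma)=\Lambda\sigma t_j+\xi(\Lambda\sigma)x_j,\qquad b_j(\sigma)=\int_{\R^2}(\partial_pg)(A_j\zeta)\,e^{-i\sigma\zeta_1}\,d\zeta .
\]
The points $x_j^\infty$ occurring in this sum are distinct, and $\xi''(\tau)\sim-\frac4{25}\tau^{-9/5}$. Hence $|\theta_j''-\theta_l''|\ge C^{-1}\Lambda^{1/5}$ on $[1,2]$ for $j\ne l$. By van der Corput's second derivative estimate \cite[Chapter VIII]{Ste93},
\[
\int_1^2e^{-i(\theta_j-\theta_l)}b_j\bar b_l\,d\sigma=O(\Lambda^{-1/10}).
\]
It follows that
\begin{equation}\label{eq:limit}
[\eta\,\partial_pG(V)]^2\longrightarrow\sum_{j:\ t_j^\infty=0}\int_1^2|b_j|^2\,d\sigma .
\end{equation}

Let $n=(n_1,n_2)$ be the first row of $A_1^{-1}$. Since
\[
DV=\begin{pmatrix}U_t&U_x\\ U_{xt}&U_{xx}\end{pmatrix},\qquad U_x(z_1)=p_0,
\]
we have $n_2=-p_0/\det A_1\ne0$. A change of variables gives
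\[
b_1(\sigma)=|\det A_1|^{-1}\,i\sigma n_2\,\tilde g(\sigma n).
\]
The function $\sigma\mapsto\tilde g(\sigma n)$ is entire and equals $1$ at $\sigma=0$. So the limit in \eqref{eq:limit} is positive, which contradicts \eqref{eq:small}.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{thm:2}.}
Let $F$ lie outside all the sets $\A(R,v_0)$ with $v_0\in\mathbb Q^2$, $p_0\ne0$. By Proposition \ref{prop:nowhere}, this defines a residual subset of $\X$ and of $\Xev$. Let $u$ satisfy \eqref{eq:two}, where we may assume $\alpha\le1$.

\emph{The solution is localised.} By \eqref{eq:kato} with $b=0$ and by \eqref{eq:ibp},
\[
\frac d{dt}\int u^2\psi(x-r)\le C\int u^2\psi'(x-r)
\]
uniformly in $r\in\R$. Recall that $\psi'\le\min(\psi,1-\psi)$ and that the mass is conserved. Apply Gronwall's lemma forwards from $t_1$ and backwards from $t_2$. For $t\in[t_1,t_2]$ and $r\ge0$ we get
\[
\int u(t)^2\psi(x-r)+\int u(t)^2\big(1-\psi(x+r)\big)\le Ce^{-\alpha r}.
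\]
Interpolation with the $H^2$ bound on unit intervals shows that $v=(u,u_x)$ decays exponentially, uniformly in $t$. So near each interior time, $u$ is a time translate of an $R$-localised solution. By Lemma \ref{lem:smooth} it is smooth, and by interpolation all its derivatives decay exponentially, locally uniformly in $t\in(t_1,t_2)$.

\emph{The Jacobian vanishes.} Suppose $\det Dv\ne0$ at some point. Choose a compact interval $I\subset(t_1,t_2)$ whose interior contains its time coordinate. Then $v(\operatorname{int}I\times\R)$ has nonempty interior. The critical values of $v|_{I\times\R}$ form a null set by Sard's theorem, and this set is closed in $\R^2\setminus\{0\}$ by the decay. So there is a rational $v_0\in v(\operatorname{int}I\times\R)$ with $p_0\ne0$ such that neither $v_0$ nor $v_0^*$ is a critical value. After a time translation, (a) and (b) hold for large $R$. This contradicts the choice of $F$. Hence
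\begin{equation}\label{eq:jac}
u_tu_{xx}-u_xu_{xt}\equiv0 .
\end{equation}

\emph{The solution travels.} If $u\ne0$, then $u(t)\ne0$ for all $t$, by conservation of mass. Fix $t\in(t_1,t_2)$. By \eqref{eq:jac}, the ratio $u_t/u_x$ is constant on each interval where $u_x\ne0$. Take one such interval, call the ratio $-c$, and let $I_c$ be the largest interval containing it on which $u_t+cu_x=0$.

On $I_c$ the function $u_x$ is a nontrivial solution of the linear fourth-order equation $(E''(u)+c)u_x=0$, whose coefficients are smooth on $\R$. So $u_x$ cannot vanish to infinite order at a finite endpoint of $I_c$. Just beyond such an endpoint we would therefore have $u_x\ne0$ and $u_t+c'u_x=0$ for some constant $c'$. Comparing Taylor series at the endpoint gives $c'=c$, contrary to maximality. Thus $I_c=\R$.

We have shown that $u_t=-c(t)u_x$, and $c(t)=-\langle u_t,u_x\rangle/\langle u_x,u_x\rangle$ is continuous. So $u=\phi(x-X(t))$ with $X'=c(t)$. The equation reads $\partial_x(E'(\phi)+c(t)\phi)=0$. Hence $c$ is constant and $E'(\phi)+c\phi=0$. \qed

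\medskip\noindent\textbf{Proof of Corollary \ref{cor:2}.}
Apply Lemma \ref{lem:mono} with a slope $b'\in(c_*,b)$. By interpolation, for large $T$ we have $|v|\le\delta_0$ on $\{t\le-T,\ x>bt\}$ and on $\{t\ge T,\ x<bt\}$. Let $r\ge0$. For $t\le-T$, the line $x=r+b't$ is at distance at least $r+(b-b')|t|$ from the set $\{|v|>\delta_0\}$. Moreover $\int u^2\psi(x-r-b't)\to0$ as $t\to-\infty$. Integrating over $(-\infty,-T]$ gives
\[
\int u(-T)^2\psi(x-r+b'T)\le Ce^{-\alpha r}.
\]
In the same way, the line $x=-r+b't$ for $t\ge T$ and conservation of mass give
\[
\int u(T)^2\big(1-\psi(x+r-b'T)\big)\le Ce^{-\alpha r}.
\]
So \eqref{eq:two} holds on $[-T,T]$ with exponent $\alpha/2$. Theorem \ref{thm:2} applies for all large $T$. \qed

\section{The stability criterion}\label{sec:stab}

We first describe all the solutions that remain near a wave, whether or not the wave is stable. The monotonicity argument is that of Martel and Merle \cite{MM00,MM01}, with Theorem \ref{thm:2} in the place of their Liouville theorem.

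\begin{prop}\label{prop:trap}
Let $F$ satisfy the conclusion of Theorem \ref{thm:2}. Let $\phi$ be a tame wave of speed $c$, and let $c_*<\beta<c$. There are $\eps_0,C>0$ with the following property. If $u$ is a solution on $[0,\infty)$ with $d(u(t))\le\eps\le\eps_0$ for all $t$, then there are a $C^1$ function $y$ and a wave $(\phi_+,c_+)=(\phi_s,c_s)$, with $|s|\le C\eps$, such that \eqref{eq:conv} holds and
\[
\|u(t,\cdot+y(t))-\phi\|_{H^2}\le C\eps,\qquad u(t,\cdot+y(t))\rightharpoonup\phi_+\ \text{ in }H^2\text{ as }t\to+\infty .
\]
\end{prop}

\begin{proof}
\emph{Step 1: modulation.} The function $(t,y)\mapsto\langle u(t),\phi'(\cdot-y)\rangle$ is $C^1$, and $u$ is continuous in $L^2$. The implicit function theorem gives a $C^1$ function $y$ such that $\tilde u(t)=u(t,\cdot+y(t))$ satisfies $\langle\tilde u,\phi'\rangle=0$ and $\|\tilde u-\phi\|_{H^2}\le C\eps$. Differentiating the orthogonality condition, we find
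\[
y'=\Theta(\tilde u),\qquad\Theta(W):=\frac{\langle E'(W),\phi''\rangle}{\langle W',\phi'\rangle}.
\]
Near $\phi$, the functional $\Theta$ is Lipschitz and weakly sequentially continuous on $H^2$. Its value at a solitary wave is the speed of that wave. So $y'\ge(c+\beta)/2$ if $\eps_0$ is small.

\emph{Step 2: monotonicity.} Fix $b\in(c_*,\beta)$, and take $\alpha$ and $\delta_0$ from Lemma \ref{lem:mono}. For small $\eps_0$, the set $\{|v(t,\cdot)|>\delta_0\}$ lies within a fixed distance of $y(t)$. Put
\[
I_r(t)=\int\tilde u(t)^2\psi(x-r)\,dx,\qquad m_+=\limsup_{t\to\infty}\int_{x>\beta t}u(t)^2\,dx .
\]
Let $r\ge0$ and $t_1\ge0$. For $0\le t\le t_1$, the line $x=y(t_1)+r-b(t_1-t)$ lies at least $r+(\beta-b)(t_1-t)$ to the right of $y(t)$. Its position at $t=0$ tends to $+\infty$ with $t_1$. Integrating Lemma \ref{lem:mono} gives
\begin{equation}\label{eq:right}
\limsup_{t_1\to\infty}I_r(t_1)\le Ce^{-\alpha r}.
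\end{equation}
For $t\ge t_1$, the line $x=y(t_1)-r+b(t-t_1)$ lies at least $r+(\beta-b)(t-t_1)$ to the left of $y(t)$. As $t\to\infty$ it falls arbitrarily far behind $\beta t$. So the same lemma gives
\begin{equation}\label{eq:left}
m_+\le I_{-r}(t_1)+Ce^{-\alpha r}\qquad\text{for all }t_1\ge0 .
\end{equation}

Let $W$ be a weak limit of $\tilde u(t_n)$, with $t_n\to\infty$. Since $y(t)-\beta t\to\infty$, we have $\int W^2\le m_+$. Local strong convergence and \eqref{eq:right} give $I_{-r}(t_n)\to\int W^2\psi(x+r)$. From \eqref{eq:right} and \eqref{eq:left} we conclude that
\begin{equation}\label{eq:W}
\int W^2=m_+,\qquad\int_{|x|>r}W^2\le Ce^{-\alpha r}.
\end{equation}

\emph{Step 3: the limit.} Along a subsequence, $u(t_n+t,\,x+y(t_n))$ converges on $|t|\le1$ to a solution $U$ with $U(0)=W$. Since $y'$ is bounded, each $U(t)$ is a translate of a weak limit point of $\tilde u$. So $U(t)$ decays exponentially by \eqref{eq:W}. By Theorem \ref{thm:2}, $W$ is a solitary wave; it is nonzero because $\|W-\phi\|_{H^2}\le C\eps$. Its speed is $\Theta(W)=c+O(\eps)$, and $\langle W,\phi'\rangle=0$. Hence $W=\phi_s$ with $|s|\le C\eps$.

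By tameness, the condition $\int\phi_s^2=m_+$ leaves at most two values of $s$. The curve $\tilde u$ is bounded and weakly continuous, so its set of weak limit points is connected. That set is therefore a single wave $\phi_+$, and $y'=\Theta(\tilde u)\to c_+$. Finally,
\[
\limsup_{t\to\infty}\int_{x>\beta t}|u-\phi_+(\cdot-y(t))|^2=m_+-2\int\phi_+^2+\int\phi_+^2=0 .
\]
Interpolation with the $H^2$ bound gives \eqref{eq:conv}.
\end{proof}

The next lemma says that radiation carries a positive amount of $E+\beta M$.

\begin{lem}\label{lem:split}
Let $\beta>c_*$ and $S=E+\beta M$. There are $\kappa,\eps_1>0$ such that, if $u_n\rightharpoonup W$ in $H^2$ and $\|u_n-W\|_{H^2}\le\eps_1$, then
\[
S(u_n)\ge S(W)+\kappa\|u_n-W\|_{H^2}^2+o(1).
\]
\end{lem}

\begin{proof}
Put $r_n=u_n-W$. On bounded sets, $|F(v_1+v_2)-F(v_1)-F(v_2)|\le C|v_1||v_2|$. The pair $(r_n,r_n')$ is bounded in $L^2$ and tends to zero locally uniformly. Hence $S(u_n)=S(W)+S(r_n)+o(1)$. The quadratic part of $S$ is coercive on $H^2$, because $\beta>a_-^2/4$. The remainder is $O(\|r_n\|_{H^2}^3)$.
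\end{proof}

\begin{prop}\label{prop:unstable}
Let $F$ satisfy the conclusion of Theorem \ref{thm:2}. A tame wave of speed $c>c_*$ that is not a local minimiser is unstable.
\end{prop}

\begin{proof}
Fix $\beta\in(c_*,c)$ and a small $\eps>0$. Let $u$ be an energy solution on $[0,\infty)$ with $M(u(0))=M(\phi)$ and $d(u(t))\le\eps$ for all $t$. We claim that $E(u(0))\ge E(\phi)$.

Let $\phi_+=\phi_s$ be the wave given by Proposition \ref{prop:trap}. Weak convergence and Lemma \ref{lem:split} give
\[
M(\phi_+)\le M(\phi),\qquad S(\phi_+)\le S(u(0)).
\]
By tameness the mass is monotone on the arc from $\phi$ to $\phi_+$, so it is nonincreasing there. Along this arc $dS=(\beta-c_s)\,dM$ with $c_s>\beta$. Hence $S(\phi)\le S(\phi_+)\le S(u(0))$, which proves the claim.

Since $\phi$ is not a local minimiser, there are data arbitrarily close to $\phi$ with the same mass and smaller energy. By the claim, no energy solution with such a datum stays in $\{d\le\eps\}$ for all $t\ge0$. The solution provided by Lemma \ref{lem:exist}, with $K$ large, must therefore leave this set.
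\end{proof}

The converse is a local version of the argument of Cazenave and Lions \cite{CL82}. It holds for every $F$.

\begin{prop}\label{prop:stable}
A tame local minimiser of speed $c>c_*$ is stable.
\end{prop}

\begin{proof}
Let $d_*$ be the distance to the translates of $\phi$ in $H^{7/4}$. It is continuous along solutions, by Lemma \ref{lem:kato}. We have $H^{7/4}\subset W^{1,\infty}$ and
\[
\|u''\|_{L^2}^2-\|\phi''\|_{L^2}^2=\|(u-\phi)''\|_{L^2}^2+2\langle\phi'''',u-\phi\rangle .
\]
Hence
\begin{equation}\label{eq:dd}
\|u-\phi\|_{H^2}^2\le C\big(\|u-\phi\|_{H^{7/4}}+(E(u)-E(\phi))_+\big)\qquad\text{if }\|u-\phi\|_{H^{7/4}}\le1 .
\end{equation}
So it suffices to show, for each small $\rho>0$, that energy solutions starting close enough to $\phi$ never reach $d_*=\rho$.

Suppose this fails. After translations, we find $u_n\in H^2$ with
\[
d_*(u_n)=\|u_n-\phi\|_{H^{7/4}}=\rho,\qquad M(u_n)\to M(\phi),\qquad\limsup E(u_n)\le E(\phi).
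\]
By \eqref{eq:dd}, $\|u_n-\phi\|_{H^2}\le C\sqrt\rho$ for large $n$. Pass to a subsequence with weak limit $W$. Then $M(W)\le M(\phi)$. Let $\lambda_0\ge1$ be defined by $M(\lambda_0W)=M(\phi)$, and fix $\beta\in(c_*,c)$. For $1\le\lambda\le\lambda_0$, the derivative $\frac d{d\lambda}S(\lambda W)$ is close to $(\beta-c)\int\phi^2<0$, since $\rho$ is small. Local minimality and Lemma \ref{lem:split} now give
\[
S(\phi)\le S(\lambda_0W)\le S(W)\le S(\phi)-\kappa\limsup\|u_n-W\|_{H^2}^2 .
\]
So $u_n\to W$ in $H^2$. Thus $d_*(W)=\rho$, and $W$ has the same mass and energy as $\phi$. Then $W$ is also a local minimiser, hence a solitary wave with speed close to $c$. By tameness it is a translate of $\phi$. This contradicts $d_*(W)=\rho$.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{thm:1} and Corollary \ref{cor:1}.}
Let $\mathscr R$ be the intersection of the residual subsets of $\X$ given by Theorem \ref{thm:2} and Proposition \ref{prop:tame}. For $F\in\mathscr R$, all waves of speed $c>c_*$ are tame. In particular they form smooth curves up to translations, and only countably many are degenerate. Proposition \ref{prop:unstable} gives (i)$\Rightarrow$(iii), and Proposition \ref{prop:stable} gives (iii)$\Rightarrow$(i). Proposition \ref{prop:trap} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) holds by definition. The equivalence with (iv), and Corollary \ref{cor:1}, follow from Lemma \ref{lem:index}.

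In $\Xev$, take the residual set of Theorem \ref{thm:2}. Nondegenerate waves are tame, so the same propositions apply to them. \qed

\begin{thebibliography}{EKPV07}
\bibitem[BSS87]{BSS87} J. L. Bona, P. E. Souganidis, W. A. Strauss, \emph{Stability and instability of solitary waves of Korteweg--de Vries type}, Proc. Roy. Soc. London A 411 (1987).
\bibitem[BD02]{BD02} T. J. Bridges, G. Derks, \emph{Linear instability of solitary wave solutions of the Kawahara equation and its generalizations}, SIAM J. Math. Anal. 33 (2002).
\bibitem[BCT96]{BCT96} B. Buffoni, A. R. Champneys, J. F. Toland, \emph{Bifurcation and coalescence of a plethora of homoclinic orbits for a Hamiltonian system}, J. Dynam. Differential Equations 8 (1996).
\bibitem[CLM94]{CLM94} S. E. Cappell, R. Lee, E. Y. Miller, \emph{On the Maslov index}, Comm. Pure Appl. Math. 47 (1994).
\bibitem[CL82]{CL82} T. Cazenave, P.-L. Lions, \emph{Orbital stability of standing waves for some nonlinear Schr\"odinger equations}, Comm. Math. Phys. 85 (1982).
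\bibitem[CDB09a]{CDB09a} F. Chardard, F. Dias, T. J. Bridges, \emph{Computing the Maslov index of solitary waves. Part 1}, Physica D 238 (2009).
\bibitem[CDB09b]{CDB09b} F. Chardard, F. Dias, T. J. Bridges, \emph{On the Maslov index of multi-pulse homoclinic orbits}, Proc. Roy. Soc. A 465 (2009).
\bibitem[CH07]{CH07} C.-N. Chen, X. Hu, \emph{Maslov index for homoclinic orbits of Hamiltonian systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).
\bibitem[CP07]{CP07} M. Chugunova, D. Pelinovsky, \emph{Two-pulse solutions in the fifth-order KdV equation: rigorous theory and numerical approximations}, Discrete Contin. Dyn. Syst. B 8 (2007).
\bibitem[Cuc09]{Cuc09} S. Cuccagna, \emph{On instability of excited states of the nonlinear Schr\"odinger equation}, Physica D 238 (2009).
\bibitem[CPV05]{CPV05} S. Cuccagna, D. Pelinovsky, V. Vougalter, \emph{Spectra of positive and negative energies in the linearized NLS problem}, Comm. Pure Appl. Math. 58 (2005).
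\bibitem[EKPV07]{EKPV07} L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, \emph{On uniqueness properties of solutions of the $k$-generalized KdV equations}, J. Funct. Anal. 244 (2007).
\bibitem[GGSZ]{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara, C. Zeng, \emph{On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting}, arXiv:2107.14566.
\bibitem[GSS87]{GSS87} M. Grillakis, J. Shatah, W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, I}, J. Funct. Anal. 74 (1987).
\bibitem[GSS90]{GSS90} M. Grillakis, J. Shatah, W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, II}, J. Funct. Anal. 94 (1990).
\bibitem[HP17]{HP17} X. Hu, A. Portaluri, \emph{Index theory for heteroclinic orbits of Hamiltonian systems}, arXiv:1703.03908 (2017).
\bibitem[KM18]{KM18} A. Kabakouala, L. Molinet, \emph{On the stability of the solitary waves to the (generalized) Kawahara equation}, J. Math. Anal. Appl. 457 (2018).
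\bibitem[Kat83]{Kat83} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem[KPV93]{KPV93} C. E. Kenig, G. Ponce, L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993).
\bibitem[KO92]{KO92} S. Kichenassamy, P. J. Olver, \emph{Existence and nonexistence of solitary wave solutions to higher-order model evolution equations}, SIAM J. Math. Anal. 23 (1992).
\bibitem[Lev99]{Lev99} S. Levandosky, \emph{A stability analysis of fifth-order water wave models}, Physica D 125 (1999).
\bibitem[LZ22]{LZ22} Z. Lin, C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022).
\bibitem[MM00]{MM00} Y. Martel, F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. 79 (2000).
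\bibitem[MM01]{MM01} Y. Martel, F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).
\bibitem[Mu\~n10]{Mun10} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010).
\bibitem[PS22]{PS22} R. Parker, B. Sandstede, \emph{Periodic multi-pulses and spectral stability in Hamiltonian PDEs with symmetry}, J. Differential Equations (2022), arXiv:2010.05728.
\bibitem[Sig93]{Sig93} I. M. Sigal, \emph{Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
\bibitem[SW99]{SW99} A. Soffer, M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).
\bibitem[Ste93]{Ste93} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
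\bibitem[Tay00]{Tay00} M. E. Taylor, \emph{Tools for PDE}, American Mathematical Society, 2000.
\end{thebibliography}

\end{document}
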